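# Lipschitz-free spaces over ℝⁿ: the dimension is an isomorphic invariant, but not a local one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\mathcal F(\mathbb R^m)$ does not embed into $\mathcal F(\mathbb R^n)$ when $m>n$. Hence, for each $0<p\le1$, the spaces $\mathcal F_p(\mathbb R^n)$ are pairwise non-isomorphic. In contrast, every finite-dimensional normed space is almost isometric to an almost $1$-complemented subspace of $\mathcal F(\mathbb R^3)$. Consequently $\mathcal F(\mathbb R^3)$ has no finite cotype, and every finite metric space embeds almost isometrically into the Wasserstein space $W_1$ over $\mathbb R^3$. It also follows that the spaces $\mathrm{Lip}_0(\mathbb R^n)$, $n\ge3$, are mutually isomorphic and fail the approximation property.

## 1. Introduction

All spaces are real, and $I=[0,1]$. For a pointed metric space $M$, let $\mathrm{Lip}_0(M)$ be the space of Lipschitz functions vanishing at the base point. Its canonical predual is the Lipschitz-free space $\mathcal F(M)$. The space $\mathcal P(M)$ of Radon probability measures with finite first moment, with the Wasserstein distance $W_1$, is isometric to a subset of $\mathcal F(M)$.

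Albiac, Ansorena, Cúth and Doucha [1, 2] studied the $p$-Banach analogues $\mathcal F_p(M)$, where $\mathcal F_1=\mathcal F$. They paid particular attention to bases, nets and finite-dimensional subspaces for subsets of Euclidean spaces. Two basic questions in this setting have remained open even for $p=1$.

**Does the space determine the dimension?** Henkin [12] proved that $C^1(I^2)\not\simeq C^1(I)$, and Kislyakov [17] proved that $C^1(I^2)$ is not a quotient of a $C(K)$-space. Naor and Schechtman [19] proved that $\mathcal F(\mathbb R^2)$ does not embed into $L_1=\mathcal F(\mathbb R)$; see [10] for recent quantitative results. Kania and Kąkol [15] showed that it does not embed into $\mathcal F(\mathbb R\times\mathbb Z^k)$ either. These results separate dimension one from the others. No two dimensions $m,n\ge2$ had been separated; see [8] and [18, Problem 1]. For the duals, it was known that $\mathrm{Lip}_0(\mathbb R^n)\simeq\mathrm{Lip}_0(\mathbb Z^n)$ [7].

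**What are its finite-dimensional subspaces?** Bourgain [6] showed that $\mathcal F(\ell_1)$ has no finite cotype, so that $\mathcal P(\ell_1)$ contains all finite metric spaces with bounded distortion. He raised the corresponding question for the plane. Andoni, Naor and Neiman [5] showed that for $p>1$ the space $W_p$ over $\mathbb R^3$ contains the $1/p$-snowflakes of all finite metric spaces. They recorded the case $p=1$ as open in every finite dimension $n\ge2$.

We answer the first question completely, and the second for all $n\ge3$.

**Theorem A.** Let $m>n\ge1$.

1. There is no bi-Lipschitz embedding of $\mathcal P(I^m)$ into $\mathcal F(\mathbb R^n)$. In particular, $\mathcal F(\mathbb R^m)$ is not isomorphic to a subspace of $\mathcal F(\mathbb R^n)$.
2. For $0<p\le 1$, $\mathcal F_p(\mathbb R^m)$ is not isomorphic to a complemented subspace of $\mathcal F_p(\mathbb R^n)$.
3. $C^1(I^m)$ is not isomorphic to a quotient of $C^1(I^n)$.

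**Theorem B.** For every finite-dimensional normed space $X$ and every $\varepsilon>0$ there are linear maps
$$T:X\to\mathcal F(\mathbb Z^3)\subset\mathcal F(\mathbb R^3),\qquad P:\mathcal F(\mathbb R^3)\to X$$
with $PT=\mathrm{Id}_X$ and $\|P\|\,\|T\|\le1+\varepsilon$.

Let $\mathcal J=(\sum_k G_k)_{\ell_1}$ be Johnson's space [13]. Here $(G_k)$ is a sequence of finite-dimensional spaces that is dense in every Banach–Mazur compactum, with each term repeated infinitely often.

**Corollary C.**

1. For $n\ge3$, $\mathcal F(\mathbb R^n)$ has no finite cotype. Neither has $\mathcal F(\ell_2)$.
2. Every finite metric space embeds into $\mathcal P(I^3)$ with distortion arbitrarily close to $1$.
3. $\mathcal F(\mathbb Z^n)\simeq\mathcal J$ for every $n\ge3$.
4. $\mathrm{Lip}_0(M)\simeq\mathcal J^*$ for every separable metric space $M$ that contains a bi-Lipschitz copy of $I^3$. In particular, $\mathrm{Lip}_0(Y)\simeq\mathrm{Lip}_0(\mathbb R^3)$ for every separable Banach space $Y$ with $\dim Y\ge3$.
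5. $\mathrm{Lip}_0(\mathbb R^3)$ contains a complemented copy of the dual of every separable Banach space. It fails the approximation property, the Dunford–Pettis property and the Grothendieck property.

Thus $\mathcal F(\mathbb R^3),\mathcal F(\mathbb R^4),\dots$ are pairwise non-isomorphic but have isomorphic duals. The proof of Theorem B needs three dimensions, and we do not settle the cotype of $\mathcal F(\mathbb R^2)$.

The localization argument for Theorem A is in the spirit of the compensated compactness of Murat and Tartar. For Theorem B, the idea of representing a metric space by wires in $\mathbb R^3$ appears in [5]. Our disjoint periodic tubes resemble the Mikado flows of [9], and our weights are a form of Riesz product. The main new step is to nest the tubes so that transport along them costs almost nothing, in one coordinate direction after another.

## 2. Proof of Theorem A

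Let $\mathcal X_n$ be the separable Banach space of all $f\in C^1(\mathbb R^n)$ such that $f(0)=0$ and $\nabla f$ vanishes at infinity, with norm $\|\nabla f\|_\infty$.

A $1$-Lipschitz function on a finite subset of $\mathbb R^n$ has a compactly supported $1$-Lipschitz extension, which can be mollified. Therefore $\mathcal X_n$ norms $\mathcal F(\mathbb R^n)$, that is, $\mathcal F(\mathbb R^n)\subset\mathcal X_n^*$ isometrically.

**Proposition 1.** Let $m>n$, and let $B:\mathcal X_n\to\mathrm{Lip}_0(I^m)$ be bounded and linear. For almost every unit vector $\theta\in\mathbb R^m$ and every $\psi\in C_c^\infty((0,1)^m)$,
$$\lim_{\lambda\to\infty}\ \sup_{\|f\|\le1}\Big|\int\psi(x)\,e^{-\mathrm i\lambda\theta\cdot x}\,\nabla Bf(x)\,dx\Big|=0 .$$

*Proof.* **Step 1: a kernel.** We claim that there are a finite positive Borel measure $\sigma$ on $I^m\times\mathbb R^n$ and a bounded Borel field $M$ of real $m\times n$ matrices such that
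$$\int\psi\,\nabla Bf\,dx=\int\psi(x)\,M(x,y)\nabla f(y)\,d\sigma(x,y)\tag{1}$$
for all $\psi\in C(I^m)$ and $f\in\mathcal X_n$.

Partition $I^m$ into congruent cubes $Q$ with centres $x_Q$. By the Hahn–Banach and Riesz theorems, there are matrix-valued measures $\beta_Q$ on $\mathbb R^n$, of variation at most $m\|B\||Q|$, such that $\int_Q\nabla Bf=\int d\beta_Q\,\nabla f$. The measures $\sum_Q\delta_{x_Q}\otimes\beta_Q$ are uniformly bounded. Take a weak* limit as the mesh tends to zero, and write it in polar form as $M\sigma$. This gives (1).

**Step 2: the direction.** The range of each $M(x,y)$ is a proper subspace of $\mathbb R^m$. By Fubini's theorem, almost every unit vector $\theta$ satisfies
$$\theta\notin\operatorname{Ran}M(x,y)\quad\text{for $\sigma$-almost every }(x,y).\tag{2}$$
Fix such a $\theta$.

**Step 3: localization.** Suppose the conclusion fails for some $\psi_0$. Then there are $c>0$, $\lambda_j\to\infty$ and $\|f_j\|\le1$ with $|L_j(\psi_0,f_j)|\ge2c$, where
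$$L_j(\psi,f)=\int\psi\,E_j\,\nabla Bf\,dx,\qquad E_j(x)=e^{-\mathrm i\lambda_j\theta\cdot x}.$$
By Arzelà–Ascoli we may assume that $(f_j)$ converges locally uniformly. By the Riemann–Lebesgue lemma, a further subsequence satisfies $|L_j(\psi_0,f_{j-1})|\le c$. Thus $g_j=f_j-f_{j-1}$ satisfies
$$\|g_j\|\le2,\qquad g_j\to0\text{ locally uniformly},\qquad|L_j(\psi_0,g_j)|\ge c .$$
We may also assume that $E_j(x)\nabla g_j(y)$ converges weakly in $L_2(\sigma;\mathbb C^n)$ to some $h$.

Let $\psi\in C_c^\infty((0,1)^m)$ and $\chi\in C_c^\infty(\mathbb R^n)$. Since $g_j\nabla\chi\to0$ uniformly, the sequence $(\chi g_j)$ is bounded in $\mathcal X_n$, and (1) gives
$$L_j(\psi,\chi g_j)\longrightarrow\int\psi(x)\chi(y)\,Mh\,d\sigma .$$
If $\xi\perp\theta$, then $\partial_\xi E_j=0$, so
$$\xi\cdot L_j(\psi,\chi g_j)=-\int E_j\,(\partial_\xi\psi)\,B(\chi g_j)\,dx=O(1/\lambda_j).$$
The last estimate follows by integrating by parts in the direction $\theta$, because the functions $(\partial_\xi\psi)B(\chi g_j)$ are compactly supported and uniformly Lipschitz.

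Since $\psi$, $\chi$ and $\xi$ are arbitrary, $Mh\in\mathbb C\theta$ almost everywhere on $(0,1)^m\times\mathbb R^n$. Applying (2) to the real and imaginary parts gives $Mh=0$ there. Hence $L_j(\psi_0,g_j)\to\int\psi_0Mh\,d\sigma=0$, a contradiction. ∎

*Proof of Theorem A.* Fix $\psi\in C_c^\infty((0,1)^m)$ with $\int\psi=1$. For a unit vector $\theta$, put $s_\lambda(x)=\lambda^{-1}\sin(\lambda\theta\cdot x)$, and define $\mu_\lambda\in\mathcal F(I^m)$ by
$$\langle g,\mu_\lambda\rangle=\int\psi(x)\cos(\lambda\theta\cdot x)\,\partial_\theta g(x)\,dx .$$
Then $\mathrm{Lip}(s_\lambda)\le1$ and $\langle s_\lambda,\mu_\lambda\rangle\to\frac12$.

(1) Let $T:\mathcal F(I^m)\to\mathcal X_n^*$ be bounded and linear. Proposition 1, applied to $B=T^*|_{\mathcal X_n}$, gives a $\theta$ for which $\|T\mu_\lambda\|\to0$. Thus $\mathcal F(I^m)$ does not embed linearly into $\mathcal X_n^*$.

We reduce the nonlinear statement to this by weak* differentiation, following Heinrich and Mankiewicz. We use [4, Theorem 3.5]: a Lipschitz map $\Psi$ from a cube in $\mathbb R^d$ to the dual of a separable space has, at almost every $t$, a weak* derivative $D$ satisfying
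$$\|Ds\|=\lim_{r\downarrow0}\|\Psi(t+rs)-\Psi(t)\|/r\qquad(s\in\mathbb R^d).$$

Suppose that $\Phi:\mathcal P(I^m)\to\mathcal X_n^*$ is bi-Lipschitz, with lower and upper constants $c$ and $C$. Let $(p_k)$ be a dense sequence of distinct nonzero points of $I^m$. For $t\in I^{\mathbb N}$ put
$$\Psi(t)=\Phi\Big(\delta_0+\sum_{k\ge1}2^{-k}t_k(\delta_{p_k}-\delta_0)\Big).$$
By Fubini's theorem there is a $t$ at which the quoted conclusion holds in the first $d$ variables for every $d$. These derivatives define a linear map $D$ on finitely supported sequences, with
$$c\Big\|\sum2^{-k}s_k\delta_{p_k}\Big\|_{\mathcal F}\le\|Ds\|\le C\Big\|\sum2^{-k}s_k\delta_{p_k}\Big\|_{\mathcal F}.$$
This yields a linear embedding of $\mathcal F(I^m)$ into $\mathcal X_n^*$, which is impossible.

(2) For a metric space $M$, the Banach envelope of $\mathcal F_p(M)$ is $\mathcal F(M)$ [2, Proposition 4.20]. A factorization of the identity passes to Banach envelopes, so (2) follows from (1).

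(3) Suppose that $S:C^1(I^n)\to C^1(I^m)$ is a bounded linear surjection. Then $(f,a)\mapsto S(f|_{I^n}+a)$ maps $\mathcal X_n\oplus\mathbb R$ onto $C^1(I^m)$. Put $Bf=S(f|_{I^n})-S(f|_{I^n})(0)$, and choose $\theta$ by Proposition 1. By the open mapping theorem, the functions $s_\lambda$, $\lambda\ge1$, have bounded preimages $(f_\lambda,a_\lambda)$. Then
$$\langle s_\lambda,\mu_\lambda\rangle=\langle Bf_\lambda,\mu_\lambda\rangle+a_\lambda\langle S1,\mu_\lambda\rangle\to0,$$
a contradiction. ∎

## 3. Configurations on the three-torus

We first prove Theorem B for $X=\mathcal F(G)$, where $(G,d)$ is a finite metric space. Fix $G$ and a linear order on it. The unit ball of $X$ is the absolutely convex hull of
$$\mathcal E=\{(\delta_q-\delta_p)/d(p,q):p<q\}.$$
Fix a Euclidean norm $|\cdot|$ on $X$ with $|\cdot|\ge\|\cdot\|$. Lipschitz constants always refer to the original norm $\|\cdot\|$.

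We work on $\mathbb T^3=\mathbb R^3/\mathbb Z^3$. Let $\mathcal N$ be the space of smooth vector fields with zero divergence and zero mean. Distances to $\mathcal N$ are taken in the supremum norm.

A *flow* is a family $v=(v^x)_{x\in\mathcal E}$ of smooth vector fields. Its $j$-th component $v_j$ is a map into the Euclidean space $\mathbb R^{\mathcal E}$. The flow is *consistent* if
$$\sum a_xx=0\quad\Longrightarrow\quad\sum a_xv^x\in\mathcal N .$$
Consistency says that the divergence and the mean of $v^x$ depend linearly on $x$.

For a continuous map $h$ from $\mathbb T^3$ to a Euclidean space, and a smooth $f:\mathbb T^3\to X$, put
$$[h]_j(y)=\Big(\int_0^1|h(y+te_j)|^2dt\Big)^{1/2},\qquad R_j(h,f)=\int_{\mathbb T^3}[h]_j\,[\partial_jf]_j .$$

**Definition.** Let $i\in\{0,1,2,3\}$. An *$(i,\varepsilon)$-configuration* consists of a smooth $f:\mathbb T^3\to X$ and a consistent flow
$$v=u+\sum_{1\le j\le i}h_je_j ,$$
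where the $h_j:\mathbb T^3\to\mathbb R^{\mathcal E}$ are smooth and $u$ is a flow with $u_j=0$ for $j<i$, such that:

* (a) $\mathrm{Lip}(f)<1+\varepsilon$;
* (b) $\|\int Df\,v^x-x\|<\varepsilon$ for $x\in\mathcal E$;
* (c) $\int|u^x|<1+\varepsilon$ for $x\in\mathcal E$;
* (d) $R_j(h_j,f)<\varepsilon$ for $1\le j\le i$.

When $i=0$ we have $v=u$. The map $x\mapsto-\operatorname{div}v^x$ and the linearization of $f$ then almost factor $\mathrm{Id}_X$ through $\mathcal F(\mathbb T^3)$.

When $i>0$, the cost of the parts $h_j$ is ignored, provided that $f$ varies little along the lines that carry them. We construct a configuration with $i=3$ and then lower $i$ three times.

The following lemma corrects small errors.

**Lemma 2.** Suppose that smooth vector fields $z_\Lambda$ on $\mathbb T^3$ tend to $0$ as distributions, and that $\sup_\Lambda\|\operatorname{div}z_\Lambda\|_\infty<\infty$. Then $\operatorname{dist}(z_\Lambda,\mathcal N)\to0$.

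*Proof.* We have $z_\Lambda-\int z_\Lambda-\nabla\Delta^{-1}\operatorname{div}z_\Lambda\in\mathcal N$ and $\int z_\Lambda\to0$. The operator $\nabla\Delta^{-1}$ is convolution with an integrable kernel, whose translates form a compact subset of $L_1$. Since $\operatorname{div}z_\Lambda\to0$ weak* in $L_\infty$, the convolutions tend to $0$ uniformly. ∎

## 4. Wiring a finite metric space

**Proposition 3.** A $(3,\varepsilon)$-configuration exists for every $\varepsilon>0$.

*Proof.* **The wires.** Choose pairwise distinct numbers in $(0,1)$: one number $t_p$ for each $p\in G$, one $t_{pq}$ for each ordered pair $p\ne q$, and one $s_{pq}=s_{qp}$ for each unordered pair. We denote coordinate lines in $\mathbb T^3$ by writing $*$ for the free coordinate. Let $K_p$ be the union of the lines
$$(*,t_p,t_p),\qquad(t_{pq},*,t_p),\qquad(t_{pq},t_{pq},*),\qquad \ell_{pq}\qquad(q\ne p),$$
where
$$\ell_{pq}=(*,t_{pq},s_{pq})\ \text{ if }p<q,\qquad \ell_{pq}=(t_{pq},*,s_{pq})\ \text{ if }p>q.$$
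Consecutive lines in this list meet, so $K_p\cap(0,1)^3$ is polygonally connected.

Any two coordinate lines have a coordinate that is constant on both, and they can meet only if its two values agree. Hence, for $p<q$, the sets $K_p$ and $K_q$ meet only at
$$c_{pq}=(t_{qp},t_{pq},s_{pq}).$$
This point lies on $\ell_{pq}$ and $\ell_{qp}$, and on none of the other lines.

**The function.** For $p<q$, choose a smooth cutoff $\psi_{pq}$ that equals $1$ near the closure of an open ball $B_{pq}$ centred at $c_{pq}$. Choose the supports pairwise disjoint, contained in $(0,1)^3$, and disjoint from all lines except the two through the centre. Removing the balls from the sets $K_p$ leaves disjoint compact sets. So there is a smooth $f_0:\mathbb T^3\to X$ that equals $\delta_p$ near what remains of $K_p$, for each $p$.

Pick $d_{pq}$ with $d(p,q)<d_{pq}<(1+\varepsilon)d(p,q)$. Pick a bounded smooth $1$-Lipschitz curve $\Gamma_{pq}:\mathbb R\to X$ that equals $\delta_p$ near $0$ and $\delta_q$ near $d_{pq}$. For small $r>0$ put
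$$f(y)=r\Big[\Big(1-\sum_{p<q}\psi_{pq}(y)\Big)f_0(y)+\sum_{p<q}\psi_{pq}(y)\,\Gamma_{pq}\Big(\frac{y_3-s_{pq}}r\Big)\Big].$$
Then $\mathrm{Lip}(f)\le1+O(r)$, which gives (a).

For each $p<q$, move the line $\ell_{qp}$ up by $rd_{pq}e_3$, and keep the names $K_p$ for the modified sets. Each $K_p\cap(0,1)^3$ is still polygonally connected. For small $r$, we have $f=r\delta_p$ on a neighbourhood of $K_p$.

**The flow.** Fix points $o_p\in K_p\cap(0,1)^3$. For $x=(\delta_q-\delta_p)/d(p,q)\in\mathcal E$, take a polygonal path in $(0,1)^3$ with three parts. It runs in $K_p$ from $o_p$ to $c_{pq}$, then up the vertical segment of length $rd_{pq}$, and then in $K_q$ to $o_q$.

Let $\varrho$ be a smooth probability density supported in a very small ball about $0$. Let $v^x$ be the convolution of $\varrho$ with the tangent vector measure of the path, divided by $r\,d(p,q)$. Then
$$\operatorname{div}v^x=\frac{\varrho(\cdot-o_p)-\varrho(\cdot-o_q)}{r\,d(p,q)},\qquad\int v^x=\frac{o_q-o_p}{r\,d(p,q)} .$$
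Both expressions are linear in $x$, so $v$ is consistent. Also $\int Df\,v^x=-\int f\operatorname{div}v^x=x$, which gives (b).

Let $u^x$ be the contribution of the middle segment. It is vertical, and $\int|u^x|=d_{pq}/d(p,q)$, which gives (c).

Write $v-u=\sum_jh_je_j$. If the support of $\varrho$ is small enough, then $f$ is constant on every $e_j$-line that meets the support of $h_j$. So $R_j(h_j,f)=0$, which gives (d). ∎

## 5. Removing one direction

**Proposition 4.** Let $i\in\{1,2,3\}$, $0<\delta<1$ and $\eta=\delta^{1/3}$. If an $(i,\delta)$-configuration exists, then so does an $(i-1,6\eta)$-configuration.

The plan is as follows. We concentrate $h_i$ on thin tubes parallel to $e_i$, fill the tubes with much smaller copies of the whole configuration, and repeat this $N$ times. The $e_i$-flows of all generations can then be moved into the thinnest tubes, where they cancel like independent random variables. Meanwhile, the contributions of the generations to (b) add up.

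### Step 1. A weight

The functions $[h_i]_i$ and $[\partial_if]_i$ are continuous and independent of $y_i$. Choose smooth positive majorants $a$ and $b$ of them, independent of $y_i$, with $\int ab<\delta$. For $\omega=a/b$, both $\int|h_i|^2/\omega$ and $\int|\partial_if|^2\omega$ are less than $\delta$.

If $\int\omega\le2$, then $\int|h_i|<\sqrt{2\delta}$ by Cauchy–Schwarz. We add $h_ie_i$ to $u$ and are done.

Otherwise, multiply $\omega$ by a number in $[1,2]$ so that
$$N=\int\omega\ \text{ is an even integer},\qquad\int\frac{|h_i|^2}\omega<2\delta,\qquad\int|\partial_if|^2\omega<2\delta.\tag{3}$$

### Step 2. Tubes

Choose $\phi\in C^\infty(\mathbb T)$ with $0\le\phi\le1+\delta$ and $\int\phi=1$, vanishing on a short interval $H$ centred at $0$.

Choose $\beta\in C_c^\infty(\mathbb R^2)$ with $0\le\beta\le1$ and $\int\beta^2>(1-\delta/N)\int\beta$. After shrinking $\beta$ by a dilation, the function $t\mapsto\beta(t/\sqrt{\omega(y)})$ is supported in $H^2$ for every $y$. Let $Z(y,t)$, $t\in\mathbb T^2$, be its periodization.

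Write $y'$ for the two coordinates other than $y_i$. For $j\ne i$, let $j^*$ be the index different from both $i$ and $j$. For a large integer $\Lambda$, define
$$\zeta(y)=Z(y,\Lambda y'),\qquad W=\frac\zeta{\int\zeta},\qquad g=\frac{Nh_i}\omega,$$
$$v^\circ=u+gWe_i+\sum_{j<i}\phi(\Lambda y_{j^*})\,h_je_j .$$
Put $\bar f=f\circ\rho$, where $\rho:\mathbb T^3\to\mathbb T^3$ is given by
$$\rho_i(y)=y_i,\qquad\rho_j(y)=\int_0^{y_j}\phi(\Lambda t)\,dt\quad(j\ne i).$$

As $\Lambda\to\infty$, the map $\rho$ tends uniformly to the identity. Also, boundedly and weak* in $L_\infty$,
$$\zeta\to\omega\!\int\!\beta,\qquad\zeta^2\to\omega\!\int\!\beta^2,\qquad W\to\omega/N,\qquad v^\circ\to v .$$
Since $W$ does not depend on $y_i$, the divergence
$$\operatorname{div}v^\circ=\operatorname{div}u+W\partial_ig+\sum_{j<i}\phi(\Lambda y_{j^*})\,\partial_jh_j$$
stays bounded. By Lemma 2 there are flows $r$, tending to $0$ uniformly, such that $\bar v=v^\circ+r$ satisfies $\bar v^x-v^x\in\mathcal N$ for all $x$. In particular $\bar v$ is consistent. Write
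$$\bar v=\bar u+gWe_i+\sum_{j<i}\bar v_je_j,\qquad\bar u=u+\sum_{j\ge i}r_je_j .$$

For all large $\Lambda$ the following hold.

* **(P1)** $\mathrm{Lip}(\bar f)<(1+\delta)^2$, $\ \int|\bar u^x|<1+\delta$, and $\|\int D\bar f\,\bar v^x-x\|<\delta$.
* **(P2)** $\zeta$ is independent of $y_i$, $\ 0\le\zeta\le1$, and $\int\zeta W>1-\delta/N$. Where $\zeta\ne0$, we have $\partial_j\bar f=0$ for both $j\ne i$.
* **(P3)** $\int|g|^2W<2\delta N$ and $\int|\partial_i\bar f|^2W<2\delta/N$.
* **(P4)** $R_j(\bar v_j,\bar f)<4\delta$ for $j<i$.
* **(P5)** $|\bar v_j|$, $|\partial_j\bar f|$ and $W$ are bounded by a constant $L\ge1$ independent of $\Lambda$. For $j<i$ we have $[\bar v_j]_j[\zeta]_j\le\kappa$ everywhere, where $\kappa\to0$ as $\Lambda\to\infty$.

To check these, note that $\partial_i\bar f=(\partial_if)\circ\rho$ and $\partial_j\bar f=\phi(\Lambda y_j)(\partial_jf)\circ\rho$ for $j\ne i$.

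For (P1), use also $\int D\bar f\,\bar v^x=-\int\bar f\operatorname{div}v^x\to\int Df\,v^x$. For (P2), use the weak* limits and the fact that $\zeta(y)\ne0$ forces $\Lambda y'\in H^2$ modulo $1$. Property (P3) follows from (3) and $W\to\omega/N$. Property (P4) follows from the uniform estimates
$$|\bar v_j|\le(1+\delta)|h_j|+o(1),\qquad|\partial_j\bar f|\le(1+\delta)|\partial_jf|+o(1).$$

The bounds in (P5) are clear. For its last assertion, note that $y_{j^*}$ is constant on each $e_j$-line. If $\Lambda y_{j^*}\notin H$ modulo $1$, then $\zeta=0$ on that line. Otherwise $\bar v_j=r_j$ on it. This is where the third dimension is used.

Now choose $\tau$, the reciprocal of a positive integer, and *then* $\Lambda$, so that (P1)–(P5) hold and
$$NL^{N+1}(\tau+\tau^{-N}\kappa)<\delta.\tag{4}$$
This is possible because $N$ and $L$ do not depend on $\Lambda$. These choices are now fixed, and **we drop the bars**. By (P2),
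$$\int W\,Df=0.\tag{5}$$

### Step 3. Nesting

For $1\le l\le N$ put $\tau_l=\tau^{N-l}$. Let $A_l$ be the diagonal matrix whose $j$-th entry is $\tau_l$ for $j<i$ and $1$ for $j\ge i$. For positive integers $\Lambda_1,\dots,\Lambda_N$ divisible by $\tau^{-N}$, put
$$\theta^l(y)=\Lambda_lA_ly\in\mathbb T^3 .$$
Through this substitution, functions of $\theta=(\theta^1,\dots,\theta^N)\in(\mathbb T^3)^N$ become functions of $y$.

In the rest of this section, $o(1)$ denotes a quantity whose absolute value has iterated upper limit zero when first $\Lambda_N\to\infty$, then $\Lambda_{N-1}\to\infty$, and so on. For functions it refers to the supremum norm. Finitely many such quantities can be made small simultaneously.

For continuous $\Phi$ on $(\mathbb T^3)^N$ we have
$$\int\Phi(\theta(y))\,dy=\int\Phi\,d\theta+o(1),\qquad
\int_0^1\Phi(\theta(y+te_j))\,dt=\Phi^{(j)}(\theta(y))+o(1),\tag{6}$$
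where $\Phi^{(j)}$ is the average of $\Phi$ over the variables $\theta^1_j,\dots,\theta^N_j$. Indeed, for a character both identities are exact once the ratios $\Lambda_{l+1}/\Lambda_l$ are large. The general case follows by uniform approximation.

**Weights and cutoffs.** Put $w_0=1$ and $w_l=\prod_{k\le l}W(\theta^k)$. Let $\mathbb P$ be the probability measure $w_N\,d\theta$, with expectation $\mathbb E$. Under $\mathbb P$ the variables $\theta^l$ are independent, each with density $W$.

Choose a smooth $\varphi:X\to[0,1]$ with $\varphi(S)=1$ for $|S|\le\eta$ and $\varphi(S)=0$ for $|S|\ge2\eta$. Starting from $S_0=0$ and $\chi_1=1$, define
$$S_l=S_{l-1}+(-1)^l\chi_l\,\partial_if(\theta^l),\qquad\chi_{l+1}=\chi_l\,\zeta(\theta^l)\,\varphi(S_l).$$
Thus $\chi_l$ is a smooth function of $\theta^1,\dots,\theta^{l-1}$, and
$$0\le\chi_l\le\prod_{k<l}\zeta(\theta^k).\tag{7}$$

By (5), $(S_l)$ is a $\mathbb P$-martingale. By (P3), $\mathbb E|S_N|^2<2\delta$. Doob's inequality gives $\mathbb P(\max_l|S_l|>\eta)\le2\delta/\eta^2=2\eta$. Outside this event the upper bound in (7) is an equality. So (P2) gives
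$$1\ge\mathbb E\chi_l\ge(1-\delta/N)^N-2\eta\ge1-3\eta.\tag{8}$$

**The new function.** Put
$$F=\sum_{l=1}^N(-1)^l\Lambda_l^{-1}\chi_l\,f(\theta^l).$$
Since $\chi_l$ involves only $\Lambda_1,\dots,\Lambda_{l-1}$,
$$DF=\sum_{l=1}^N(-1)^l\chi_l\,Df(\theta^l)A_l+o(1).\tag{9}$$

**The new flow.** Put
$$V'=\frac1N\sum_{l=1}^N(-1)^lw_{l-1}A_l^{-1}v(\theta^l),$$
$$V''=\frac1N\sum_{l=1}^N(-1)^lw_{l-1}\Big(u(\theta^l)+\tau_l^{-1}\sum_{j<i}v_j(\theta^l)e_j\Big)+\frac{w_N}N\sum_{l=1}^N(-1)^lg(\theta^l)\,e_i .$$
Their difference is
$$V''-V'=\frac1N\sum_{l<k}(-1)^lg(\theta^l)\,w_{k-1}\big(W(\theta^k)-1\big)e_i .$$
Fix $\Lambda_1,\dots,\Lambda_{k-1}$ and let $\Lambda_k\to\infty$. The $(l,k)$ term tends weakly to zero. Its divergence stays bounded, because $W(\theta^k)$ does not depend on $y_i$. By Lemma 2,
$$\operatorname{dist}(V''^x-V'^x,\mathcal N)=o(1)\qquad(x\in\mathcal E).\tag{10}$$

If $z\in\mathcal N$, then $A_l^{-1}z(\theta^l(y))$ is divergence-free. Hence $w_{l-1}A_l^{-1}z(\theta^l)$ has bounded divergence as $\Lambda_l\to\infty$. It also tends weakly to zero, since $z$ has mean zero. Lemma 2, the consistency of $v$, and (10) now give
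$$\operatorname{dist}\Big(\sum a_xV''^x,\mathcal N\Big)=o(1)\quad\text{whenever }\sum a_xx=0.$$

Choose a basis of $X$ inside $\mathcal E$. For each remaining $x\in\mathcal E$, apply the last estimate to the relation that expresses $x$ in this basis, and correct $V''^x$ accordingly. These relations span all relations. We obtain a **consistent** flow
$$V=V''+o(1).$$

We decompose it as $V=U+\sum_{j<i}V_je_j$, where $U=\sum_{j\ge i}V_je_j$. This has the form required for the index $i-1$.

### Step 4. The four estimates

**(a)** At a given point, let $l$ be the largest index in $\{1,\dots,N\}$ with $\chi_l\ne0$. Then $|S_{l-1}|\le2\eta$, and $\zeta(\theta^k)\ne0$ for all $k<l$. By (P2), the terms of (9) with index less than $l$ add up to the linear map $\xi\mapsto\xi_iS_{l-1}$. Since $A_l$ is a contraction,
$$\mathrm{Lip}(F)\le(1+\delta)^2+2\eta+o(1)\le1+5\eta+o(1).$$

**(b)** We have $\int DF\,z=0$ for $z\in\mathcal N$. So (10) and (a) show that $\int DF\,V^x=\int DF\,V'^x+o(1)$. By (9) and (6), this equals
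$$\frac1N\sum_{k,l}(-1)^{k+l}\int\chi_kw_{l-1}\,Df(\theta^k)A_kA_l^{-1}v^x(\theta^l)\,d\theta+o(1).$$

For $k\ne l$, integrate first in $\theta^k$. If $k>l$, the term vanishes because $\int Df=0$. If $k<l$, it vanishes by (5). The diagonal terms give
$$\int DF\,V^x=\Big(\frac1N\sum_l\mathbb E\chi_l\Big)\int Df\,v^x+o(1).$$
By (8) and (P1), $\|\int DF\,V^x-x\|\le4\eta+o(1)$.

**(c)** Since $N$ is even, the random variable $\sum_l(-1)^lg^x(\theta^l)$ has $\mathbb P$-mean zero. By independence and (P3), its variance is at most $2\delta N^2$. Using (6) and $\int w_{l-1}\,d\theta=1$, we get
$$\int|U^x|\le\int|u^x|+\frac1N\,\mathbb E\Big|\sum_l(-1)^lg^x(\theta^l)\Big|+o(1)\le1+\delta+\sqrt{2\delta}+o(1).$$

**(d)** Fix $j<i$. Up to uniform errors $o(1)$,
$$V_j=\frac1N\sum_l(-1)^l\tau_l^{-1}w_{l-1}v_j(\theta^l),\qquad\partial_jF=\sum_k(-1)^k\tau_k\chi_k\,\partial_jf(\theta^k).$$
Apply the second identity in (6), the triangle inequality in $L_2(d\theta_j^1\cdots d\theta_j^N)$, and (7). This gives
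$$[V_j]_j\le\frac1N\sum_la_l+o(1),\qquad[\partial_jF]_j\le\sum_kb_k+o(1),$$
where
$$a_l=\tau_l^{-1}[v_j]_j(\theta^l)\prod_{s<l}[W]_j(\theta^s),\qquad b_k=\tau_k[\partial_jf]_j(\theta^k)\prod_{s<k}[\zeta]_j(\theta^s).$$
By the first identity in (6),
$$R_j(V_j,F)\le\frac1N\sum_{k,l}\int a_lb_k\,d\theta+o(1).$$
There are three cases.

* If $k=l$, the integral equals $R_j(v_j,f)\big(\int[W]_j[\zeta]_j\big)^{l-1}$. Since $\int[W]_j[\zeta]_j=\int\zeta^2/\int\zeta\le1$, it is less than $4\delta$ by (P4).
* If $k<l$, then $\tau_k/\tau_l\le\tau$. So $a_lb_k\le L^{N+1}\tau$.
* If $k>l$, the product contains the factor $[v_j]_j(\theta^l)[\zeta]_j(\theta^l)\le\kappa$. So $a_lb_k\le L^{N+1}\tau^{-N}\kappa$.

By (4), $R_j(V_j,F)\le5\delta+o(1)$.

Finally, choose $\Lambda_1,\dots,\Lambda_N$ so that the errors $o(1)$ in (a)–(d) are all less than $\eta$. Then $(F,V)$ is an $(i-1,6\eta)$-configuration. This proves Proposition 4. ∎

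## 6. Proofs of Theorem B and Corollary C

*Proof of Theorem B.* First let $X=\mathcal F(G)$, and let $0<\varepsilon<1$. Proposition 3 and three applications of Proposition 4 give a $(0,\varepsilon)$-configuration $(f,v)$. Regard $f$ and $v$ as periodic on $\mathbb R^3$, and fix a smooth compactly supported probability density $w$ on $\mathbb R^3$.

Let $P:\mathcal F(\mathbb R^3)\to X$ be the linearization of $y\mapsto(f(\Lambda y)-f(0))/\Lambda$. Then $\|P\|<1+\varepsilon$. Let $\mu^x\in\mathcal F(\mathbb R^3)$ be the measure with density $-\operatorname{div}\big(w(y)v^x(\Lambda y)\big)$. As $\Lambda\to\infty$,
$$\|\mu^x\|\le\int w(y)|v^x(\Lambda y)|\,dy\to\int_{\mathbb T^3}|v^x|,\qquad P\mu^x\to\int_{\mathbb T^3}Df\,v^x.$$

Suppose $\sum a_xx=0$, and put $z=\sum a_xv^x\in\mathcal N$. Then $\sum a_x\mu^x$ has density $-\nabla w(y)\cdot z(\Lambda y)$. These densities are bounded, have a common compact support, and tend weakly to zero. By Arzelà–Ascoli, $\|\sum a_x\mu^x\|_{\mathcal F}\to0$.

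Define a linear map $T$ by $Tx=\mu^x$ on a basis contained in $\mathcal E$. Then $\|Tx-\mu^x\|\to0$ for every $x\in\mathcal E$. So, for large $\Lambda$,
$$\|T\|<1+\varepsilon,\qquad\|PT-\mathrm{Id}_X\|<\varepsilon .$$
After a small perturbation that preserves these inequalities, $T$ takes values in $\mathcal F(k^{-1}\mathbb Z^3)$ for some integer $k$. Dilations induce linear isometries of $\mathcal F(\mathbb R^3)$ after normalization, so we may take $k=1$. Replacing $T$ by $T(PT)^{-1}$ gives $PT=\mathrm{Id}_X$ and $\|P\|\|T\|\le(1+\varepsilon)^2/(1-\varepsilon)$. Since $\varepsilon$ is arbitrary, the theorem holds for $\mathcal F(G)$.

Now let $X$ be any finite-dimensional normed space. By Godefroy and Kalton [11, Theorem 3.1], the barycentre map $\mathcal F(X)\to X$, which has norm one, has a linear isometric right inverse. Approximate the values of this right inverse on a basis by finitely supported measures, and correct as above. This factors $\mathrm{Id}_X$ through $\mathcal F(G)$ for a finite $G\subset X$, with the product of the norms arbitrarily close to $1$. Composing the two factorizations finishes the proof. ∎

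*Proof of Corollary C.* (1) Apply Theorem B to $X=\ell_\infty^k$ for all $k$. The spaces in question contain $\mathcal F(\mathbb R^3)$.

(2) Apply Theorem B to $X=\mathcal F(G)$. Represent each $T\delta_p$ as a finitely supported signed measure of total mass zero. Add one finitely supported positive measure to all of them so that they become positive. Then normalize the common mass and rescale the supports into $I^3$. The $W_1$-distances between the resulting probability measures are a fixed multiple of $\|T(\delta_p-\delta_q)\|$.

For the remaining parts, write $Y\prec Z$ if $Y$ is isomorphic to a complemented subspace of $Z$. Every $\ell_1$-sum of a sequence of finite-dimensional spaces is $\prec\mathcal J$. Also $\mathcal J\simeq\ell_1(\mathcal J)$ and $\mathcal J^*\simeq\ell_\infty(\mathcal J^*)$. By Pełczyński's decomposition method, $\mathcal J\prec Y\prec\mathcal J$ implies $Y\simeq\mathcal J$, and the same holds for $\mathcal J^*$.

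(3) By Kalton's decomposition ([14]; see [3, Lemma 1.2]), $\mathcal F(\mathbb Z^n)$ is isomorphic to a complemented subspace of the $\ell_1$-sum of the free spaces over the balls of radius $2^k$ in $\mathbb Z^n$. These balls are finite, so $\mathcal F(\mathbb Z^n)\prec\mathcal J$.

Conversely, $\mathbb Z^3$ is a Lipschitz retract of $\mathbb Z^n$, so Theorem B gives $\mathcal J\prec\ell_1(\mathcal F(\mathbb Z^n))$. The last space is isomorphic to $\mathcal F(\mathbb Z^n)$ [3, Theorem 3.6].

(4) Johnson [13] showed that $Z^*\prec\mathcal J^*$ for every separable Banach space $Z$. To recall the reason, let $E_k\subset Z$ be increasing finite-dimensional subspaces with dense union. The restriction map $Z^*\to(\sum E_k^*)_{\ell_\infty}$ has a left inverse, given by pointwise limits along a free ultrafilter. In particular $\mathrm{Lip}_0(M)\prec\mathcal J^*$.

Conversely, Kaufmann [16] proved that $\mathcal F(I^3)\simeq\mathcal F(\mathbb R^3)\simeq\ell_1(\mathcal F(\mathbb R^3))$. So Theorem B gives $\mathcal J\prec\mathcal F(I^3)$. A bi-Lipschitz copy of $I^3$ is a Lipschitz retract of $M$, by coordinatewise McShane extension and truncation. Hence $\mathcal J\prec\mathcal F(M)$, and therefore $\mathcal J^*\prec\mathrm{Lip}_0(M)$.

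(5) The first assertion follows from (4) and Johnson's result. Each of the three properties passes to complemented subspaces. The approximation property fails for the dual of Enflo's separable space, the Dunford–Pettis property fails for $\ell_2$, and the Grothendieck property fails for $\ell_1=c_0^*$. ∎
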